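\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\eps}{\epsilon}
\newcommand{\Otil}{\tilde{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sighat}{\hat{\sigma}}
\newcommand{\Match}{\texttt{Match}}

\title{$(1+\eps)$-Approximate Distance to Monotonicity on Every Poset\\ with Truly Sublinear Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that approximates the distance to monotonicity of a real-valued function on an \emph{arbitrary} $n$-element poset within a factor $1+\eps$, up to a polynomially small additive error, using $n^{1-\Omega_\eps(1)}$ queries. Monotonicity has long been known to be testable on every poset with $O(\sqrt n)$ queries [Fischer et al.\ STOC'02]. To our knowledge, however, no constant-factor approximation of the distance with $o(n)$ queries was known. For factor $2$ and constant additive error we need only $\Otil(\sqrt n)$ queries. Both results extend to the Lipschitz property on any finite metric. On grids of any fixed dimension we obtain factor $1+\eps$ with polylogarithmically many queries.

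Our main tool adapts the matching oracle for induced subgraphs of Bhattacharya, Kiss and Saranurak [FOCS'23] to graphs whose edges are determined by hidden real values at the vertices.
\end{abstract}

\tableofcontents

\section{Introduction}

Monotonicity is among the oldest problems in property testing \cite{GGLRS00,DGLRRS99}. We are given a poset $(V,\preceq)$ with $n$ elements and may query an unknown function $f:V\to\R$. The function is \emph{monotone} if $f(u)\le f(v)$ whenever $u\preceq v$. Its \emph{distance to monotonicity}, $\dist(f)$, is the smallest fraction of its values that must be changed to make it monotone. The poset is known, and the cost of an algorithm is the number of queries to $f$.

Fischer et al.~\cite{FLNRRS02} showed that, on every poset, $O(\sqrt{n/\eps})$ queries distinguish $\dist(f)=0$ from $\dist(f)\ge\eps$. Yoshida \cite{Yos26} recently showed that this is nearly optimal for non-adaptive testers. Their tester rejects as soon as it sees a violated pair, so it may reject a function with very few corrupted values. Parnas, Ron and Rubinfeld \cite{PRR06} introduced \emph{tolerant testing} and \emph{distance approximation} to address such situations, with monotonicity as a main example. Twenty years of work on these tasks has produced algorithms for lines, grids, hypercubes and posets of small degree. This leaves the general case.

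\begin{question}\label{q:main}
Can the distance to monotonicity be approximated to arbitrary constant accuracy, on every poset, with $n^{1-\Omega(1)}$ queries?
\end{question}

We are not aware of any earlier $o(n)$-query algorithm for general posets, even one that only distinguishes $\dist(f)\le 0.001$ from $\dist(f)\ge 0.1$.

We answer Question~\ref{q:main} positively, in a more general setting. A \emph{constraint system} is a known function $c:V\times V\to\R\cup\{\infty\}$ with $c(v,v)=0$ that obeys the triangle inequality. A function $g:V\to\R$ \emph{satisfies} it if $g(u)-g(v)\le c(u,v)$ for all $u,v$. We write $\dist(f)$ for the relative Hamming distance from $f$ to the nearest such $g$. Monotonicity is the case where $c(u,v)=0$ for $u\preceq v$ and $c(u,v)=\infty$ otherwise. When $c$ is a metric we get the Lipschitz property \cite{JR13}.

\begin{thm}\label{thm:main}
For every $\eps\in(0,1)$ there is $\delta=2^{-O(\eps^{-7})}$ with the following property. For every constraint system on $n$ elements, a randomized algorithm makes $O_\eps(n^{1-\delta})$ queries to $f$ and with high probability returns $\tilde d$ such that
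\[
|\tilde d-\dist(f)|\le \eps\cdot\dist(f)+n^{-\delta}.
\]
\end{thm}

Thus tolerant testing is truly sublinear for every pair of constants $\eps_1<\eps_2$. When $\eps_2>2\eps_1$, it costs no more than the tester of \cite{FLNRRS02}, up to polylogarithmic factors.\footnote{The notation $\Otil(\cdot)$ suppresses factors polylogarithmic in $n$.}

\begin{thm}\label{thm:two}
For every constraint system on $n$ elements and every $\eps\in(0,1)$, a randomized algorithm makes $\Otil(\sqrt n/\eps^4)$ queries and with high probability returns $\tilde d$ such that $\dist(f)\le\tilde d\le 2\,\dist(f)+\eps$.
\end{thm}

On structured posets the same framework is much cheaper. A \emph{biclique cover of weight $s$} is a family of pairs $(U_j,W_j)$ of subsets of $V$ such that $\sum_j(|U_j|+|W_j|)\le sn$ and the relation $\preceq$ is the union of the sets $U_j\times W_j$.

\begin{thm}\label{thm:grid}
Suppose the poset has a biclique cover of weight $s$, and let $\eps,\gamma\in(0,1)$. Then $O_\eps(1)\cdot(s/\gamma)^{O(\eps^{-7})}$ queries suffice to estimate the distance to monotonicity within $\eps\cdot\dist(f)+\gamma$, with probability at least $2/3$. The grid $[m]^d$ has a cover of weight $2(\lceil\log_2 m\rceil+1)^d$.
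\end{thm}

We now compare these results with the two lines of work on which they build.

\paragraph{Distance Approximation.}
On the line, a factor of $2+\eps$ with polylogarithmically many queries follows from \cite{PRR06,ACCL07}, and Saks and Seshadhri \cite{SS17} improved the factor to $1+\eps$. For real-valued functions on $[m]^d$, the approximation factors known to us grow with $d$ \cite{PRR06,ACCL07,FR10}. Theorem~\ref{thm:grid} gives $1+\eps$ for every fixed $d$. On the $d$-dimensional hypercube, $\mathrm{poly}(d)$ queries give a factor of about $\sqrt d$ \cite{PRW22,BKR23}.

Closest to our approach are Lange, Rubinfeld and Vasilyan \cite{LRV22} and Lange and Vasilyan \cite{LV23}, who run local matching algorithms on the graph of violated pairs. The cost of such algorithms is at least the maximum degree; see \cite{CR26} for the latest bounds. In a general poset the degree can be $\Theta(n)$.

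For Boolean $f$ one can also \emph{learn} a nearly closest monotone function. This takes $O(w/\eps^2)$ labels, where $w$ is the width of the poset, and $w$ too can be $\Theta(n)$. Our results show that estimating the error of the best monotone function takes polynomially fewer labels than this, on every poset.

\begin{cor}\label{cor:width}
Let $f$ be a Boolean function on a poset of width $w$, and let $\mathcal D$ be an unknown distribution on the poset. From $O_\eps(w)$ unlabeled samples of $\mathcal D$ and $O_\eps(w^{1-\Omega_\eps(1)})$ queries to $f$, one can estimate $\min_g\Pr_{\mathcal D}[f\ne g]$ within $\eps$ with probability at least $2/3$. Here $g$ ranges over the monotone Boolean functions.
\end{cor}

\paragraph{Sublinear Matching.}
Bhattacharya, Kiss and Saranurak \cite{BKS23} estimate the maximum matching size of a graph within $\eps n$ using $n^{2-\Omega_\eps(1)}$ adjacency matrix queries. Although $n\cdot\dist(f)$ is a matching size, this bound says nothing here, since so many pairs can involve every value of $f$.

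What we take from \cite{BKS23} is the idea behind their algorithm, which develops a step of Behnezhad, Roghani and Rubinstein \cite{BRR23}. They build a matching oracle for an induced subgraph $G[A]$ while testing only $n^{1-\Omega(1)}$ vertices for membership in $A$. They then compose a constant number of these oracles, using sparser and sparser samples. For Boolean $f$, the violated pairs form an induced subgraph of a known graph, so their oracle applies with little change. For real-valued $f$ this is false, and we need a new construction.

\paragraph{Summary.}
Theorem~\ref{thm:main} settles Question~\ref{q:main}. Theorems~\ref{thm:two} and~\ref{thm:grid} give better bounds for factor $2$ and for grids; Table~\ref{tab} lists all of them. Two limitations should be kept in mind. Our bounds count queries, and the running time is polynomial rather than sublinear in Theorems~\ref{thm:main} and~\ref{thm:two}. Also, we prove no lower bounds. In particular, we do not know whether the exponent in Theorem~\ref{thm:main} has to approach $1$ as $\eps\to0$.

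\paragraph{Organization.}
Section~\ref{sec:overview} outlines the proofs, and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:oracle} constructs the matching oracle, and Section~\ref{sec:boost} turns a crude oracle into an accurate estimate. Sections~\ref{sec:main}, \ref{sec:two} and~\ref{sec:grid} prove Theorems~\ref{thm:main}, \ref{thm:two} and~\ref{thm:grid}.

\section{Technical Overview}\label{sec:overview}

Let $B$ be the bipartite graph on two copies of $V$ whose edges are the violated pairs. By Dilworth's theorem, $n\cdot\dist(f)$ is the maximum matching size of $B$. We see an edge of $B$ only after querying both endpoints, so even listing the neighbors of one vertex may cost $n$ queries. Two ingredients get around this.

\subsubsection*{Ingredient I: Short Candidate Lists from a Small Sample.}

Suppose we want a large matching in a subgraph $B[X,Y]$, and it is expensive to learn whether a vertex belongs to $X\cup Y$. We inspect a random $1/Q$ fraction of the vertices, up to lower-order factors. This sample lets us simulate the growth of a fractional matching until the edge weights reach $1/Q$. Keeping each edge with probability proportional to its weight gives a subgraph $H$ of degree $O(Q)$ that contains a large matching.

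The difficulty is to find the $H$-neighbors of a vertex $z$ without inspecting every other vertex $z'$. Whether $z'$ is a neighbor, and with what weight, depends on the unknown value $f(z')$. We observe that the possible neighborhoods of $z'$ form a chain as $f(z')$ varies. Among those that contain $z$, the smallest gives the edge the largest weight, and it can be described without knowing $f(z')$. We make $z'$ a \emph{candidate} of $z$ if the edge would be kept in this most favorable case.

Because the neighborhoods are nested, each $z'$ is a candidate of only $O(Q)$ vertices per weight level. Hence almost all candidate lists are short, and a local matching algorithm can run on $H$ by inspecting candidates only.

\subsubsection*{Ingredient II: From Crude Oracles to an Accurate Estimate.}

We maintain a multigraph of constant degree, in the manner of the weighted edge-degree constrained subgraphs of Bernstein and Stein \cite{BS15}. Each round adds a crude matching between low-degree vertices and removes edges whose endpoints have too high a degree sum. After a constant number of rounds, a simple function of the degrees approximates the matching size within $1+\eps$. This step plays the role that McGregor's algorithm \cite{McG05} plays in \cite{BKS23}, and it gives a multiplicative error.

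\subsubsection*{Result I: Factor $1+\eps$.}

The sets used in one round are defined by the oracles of the earlier rounds, so inspecting a vertex gets more expensive each time. If an inspection costs $q$ queries, we choose $Q$ polynomially larger than $q$. The sample then costs $n^{1-\Omega(1)}$ queries, and the new oracle costs $\mathrm{poly}(Q)$ per call. The exponent of $q$ grows by a constant factor per round, so it stays below $1/2$ if it starts small enough. This hierarchy of exponents is the one of \cite{BKS23}.

\subsubsection*{Result II: Factor $2$, and Grids.}

For factor $2$ we apply Ingredient~I once, with $Q=\sqrt n$, and complete the fractional matching with a random greedy matching. On grids, a fixed sparse graph supplies the candidate lists, so no sample is needed.

\section{Notations and Preliminaries}\label{sec:prelim}

We write $\mu(G)$ for the maximum matching size of $G$. In a bipartite graph, $\mu(G)$ is also the size of a minimum vertex cover and the value of a maximum fractional matching. In particular, a bipartite multigraph of maximum degree $\Delta$ has at most $\Delta\mu(G)$ edges. For edge weights $x$, let $|x|$ be the total weight and $x(z)$ the weight at the vertex $z$. ``With high probability'' means with probability $1-1/\mathrm{poly}(n)$. We assume that $n$ is sufficiently large.

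\paragraph{The Violation Graph.}
Let $L$ and $R$ be disjoint copies of $V$. The \emph{violation graph} $B$ joins $u\in L$ to $v\in R$ if $f(u)-f(v)>c(u,v)$. For $X\subseteq L$ and $Y\subseteq R$, let $B[X,Y]$ be the subgraph induced by $X\cup Y$. The next lemma is standard; compare \cite{DGLRRS99,FLNRRS02}.

\begin{lem}\label{lem:dilworth}
$n\cdot\dist(f)=\mu(B)$.
\end{lem}

\begin{proof}
By the triangle inequality, the relation $f(u)-f(v)>c(u,v)$ is a strict partial order on $V$. If $f$ agrees on $S\subseteq V$ with a function that satisfies $c$, then $S$ is an antichain of this order.

Conversely, let $S$ be an antichain and $v\notin S$. For $a,b\in S$ we have $f(a)-f(b)\le c(a,b)\le c(a,v)+c(v,b)$. So some real number lies between $\max_{a\in S}(f(a)-c(a,v))$ and $\min_{b\in S}(f(b)+c(v,b))$, and we can assign it to $v$. Repeating this step extends $f|_S$ to a function that satisfies $c$.

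Thus $n(1-\dist(f))$ is the size of a largest antichain. By Dilworth's theorem this is the least number of chains that partition $V$, which is $n-\mu(B)$.
\end{proof}

\paragraph{Oracles.}
When sets $X,Y$ are fixed, a \emph{look} at a vertex $z$ returns $f(z)$ and tells us whether $z\in X\cup Y$. A \emph{mate oracle} for a matching $M$ returns the mate of a given vertex in $M$, or reports that it has none. Random choices are stored, so repeated calls to an oracle are consistent.

\paragraph{Random Greedy Matching.}
Order the edges of a graph uniformly at random, and let $M$ be the greedy maximal matching for this order. To decide whether $e\in M$, recursively evaluate the earlier edges adjacent to $e$, in order, until one is found in $M$.

\begin{prop}[\cite{YYI12}, applied to the line graph]\label{prop:yyi}
In a graph of maximum degree at most $D$, the expected number of calls made by this recursion from a uniformly random edge is at most $D$.
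\end{prop}

\begin{prop}[{\cite[Theorem 3.5 and Lemma 4.1]{Beh21}}]\label{prop:beh}
Suppose a graph $G$ is accessed by degree queries and $i$-th neighbor queries. There is an algorithm that, given a vertex $v$, draws a random order and decides with high probability whether $v$ is matched in $M$. Its expected number of queries, summed over all $v$, is $\Otil(|V(G)|+|E(G)|)$.
\end{prop}

\paragraph{Concentration Bounds.}
We use the Chernoff bound in the following form.

\begin{prop}\label{prop:chernoff}
Let $Z$ be a sum of independent random variables in $[0,b]$, with $\E Z\le\bar\mu$. For $0<t\le\bar\mu$, we have $\Pr[|Z-\E Z|\ge t]\le2\exp(-t^2/(3b\bar\mu))$.
\end{prop}

\section{Matching Oracles for Violation Graphs}\label{sec:oracle}

This section proves the subroutine on which Theorem~\ref{thm:main} rests. Fix $X\subseteq L$ and $Y\subseteq R$, and put $A=X\cup Y$. Let $C$ be a sufficiently large absolute constant, and fix parameters
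\begin{equation}\label{eq:params}
0<\gamma\le 1/10,\qquad C\gamma^{-2}\ln n\le Q\le n.
\end{equation}

\begin{thm}\label{thm:oracle}
After $O(n\gamma^{-3}\log^2 n/Q)$ looks in expectation, we can construct a mate oracle for a matching $M$ of $B[X,Y]$ such that
\[
\E|M|\ge\mu(B[X,Y])/20-2\gamma n.
\]
Each call to the oracle makes $O(Q^4\gamma^{-9}\log^4n)$ looks in the worst case.
\end{thm}

Section~\ref{sec:lists} shows that short candidate lists are enough. Section~\ref{sec:prep} constructs such lists, and Section~\ref{sec:query} puts the two together.

\subsection{Oracles from Short Lists}\label{sec:lists}

\begin{definition}
A \emph{listed subgraph} is a subgraph $H$ of $B[X,Y]$ together with a list $\Gamma(z)$ of vertices for each $z\in A$, such that:
\begin{enumerate}
\item $\Gamma(z)$ can be computed from one look at $z$;
\item if $zz'$ is an edge of $H$, then $z'\in\Gamma(z)$ and $z\in\Gamma(z')$;
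\item looks at $z$ and $z'$ determine whether $zz'$ is an edge of $H$.
\end{enumerate}
\end{definition}

\begin{lem}\label{lem:lists}
Let $H$ be a listed subgraph, let $D\ge1$, and let $b$ be the number of lists longer than $D$. There is a mate oracle for a random matching $M\subseteq H$ with $\E|M|\ge(\mu(H)-b)/2-\gamma n$. It needs no preprocessing looks, and each call makes $O(D^4/\gamma)$ looks.
\end{lem}

\begin{proof}
Delete from $H$ the vertices whose lists are longer than $D$, and call the result $H'$. It has maximum degree at most $D$, at most $nD$ edges, and $\mu(H')\ge\mu(H)-b$. We can find the neighbors of $z$ in $H'$ with $D+1$ looks: one at $z$ and, if its list is short, one at each member of the list.

Let $M$ consist of those edges of the random greedy matching of $H'$ whose evaluation takes at most $D^2/\gamma$ calls. By Proposition~\ref{prop:yyi} and Markov's inequality, at most $nD\cdot D/(D^2/\gamma)=\gamma n$ edges exceed this bound in expectation. A maximal matching has at least $\mu(H')/2$ edges, so the size bound follows.

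To find the mate of $z$, run the truncated evaluation on each of its at most $D$ edges. Each recursive call needs two neighbor sets, so we make $O(D\cdot(D^2/\gamma)\cdot D)$ looks.
\end{proof}

\subsection{Preprocessing}\label{sec:prep}

\begin{lem}\label{lem:prep}
After $O(n\gamma^{-3}\log^2n/Q)$ looks in expectation, we obtain a listed subgraph $H$ and, for each $z\in A$, a number $\lambda(z)\in[0,1]$ that can be computed from one look at $z$. With probability at least $1-n^{-2}$, the following hold.
\begin{enumerate}
\item[(a)] There are nonnegative weights $x$ on the edges of $B[X,Y]$ with $|x(z)-\lambda(z)|\le3\gamma$ for all $z\in A$.
\item[(b)] Every edge $uv$ of $B[X,Y]$ with $\lambda(u),\lambda(v)<1$ belongs to $H$.
\item[(c)] $\mu(H)\ge\mu(B[X,Y])/9$.
\item[(d)] At most $\gamma n$ lists are longer than $D$, for a fixed integer $D=\Theta(Q\gamma^{-2}\log n)$.
\end{enumerate}
\end{lem}

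The weights $x$ come from a standard process, in which edge weights grow geometrically and a vertex freezes when it is saturated. Simulations of this process on samples appear in \cite{GGKMR18,KMNT20}. The new step is to run it on prefixes as well as on true neighborhoods.

\subsubsection{The Construction}

\paragraph{Prefixes.}
For $z\in A$, let $N(z)$ be its neighborhood in $B[X,Y]$. For $u\in L$ and $v\in R$ with $c(u,v)<\infty$, define
\begin{align*}
P(u,v)&=\{v'\in Y: f(v')+c(u,v')\le f(v)+c(u,v)\} &&\text{if } v\in Y,\\
P(v,u)&=\{u'\in X: f(u')-c(u',v)\ge f(u)-c(u,v)\} &&\text{if } u\in X.
\end{align*}
We call these sets, and the empty set, \emph{prefixes}. There are at most $2n^2+1$ of them. Three properties are immediate from the definition.
\begin{itemize}
\item[(P1)] $z\in P(z',z)$, and for fixed $z'$ the sets $P(z',z)$ form a chain under inclusion.
\item[(P2)] If $z'\in A$ and $z\in N(z')$, then $P(z',z)\subseteq N(z')$. In particular, $N(z')$ is a prefix.
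\item[(P3)] Whether $z''\in P(z',z)$ is determined by looks at $z$ and $z''$. No look at $z'$ is needed.
\end{itemize}

\paragraph{Levels.}
Let $w_i=(1+\gamma)^i/n$, and let $h$ be the largest integer with $w_h\le1/Q$. Then $h=O(\gamma^{-1}\log n)$ and $Q\le1/w_h\le1.1Q$. Put $\rho=C\gamma^{-2}\ln n/Q$, which is at most $1$.

For each $i=0,\dots,h$, sample every vertex of $L\cup R$ independently with probability $\rho$ and look at it. Let $S_i$ be the set of sampled vertices that lie in $A$. These are the only looks in the preprocessing, and their expected number is $2n\rho(h+1)=O(n\gamma^{-3}\log^2n/Q)$.

For a prefix $P$, define its \emph{load} and \emph{estimated load} at step $i$ by
\[
\sigma_i(P)=\sum_{z\in P}w_{\min(\ell(z),i)},\qquad
\sighat_i(P)=\frac1\rho\sum_{z\in P\cap S_i}w_{\min(\ell(z),i)}.
\]
Here the \emph{level} $\ell(P)$ is the least $i<h$ with $\sighat_i(P)\ge1$, or $h$ if there is no such $i$, and $\ell(z)=\ell(N(z))$.

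This is not circular. By induction on $i$, the value $\min(\ell(z),i)$ depends only on $S_0,\dots,S_{i-1}$. The same induction shows that we can compute the levels of all sampled vertices. After that, one look at $z$ gives $\ell(z)$ and, by (P3), every $\ell(P(z',z))$. Note also that $P\subseteq P'$ implies $\ell(P)\ge\ell(P')$.

\paragraph{The Output.}
Draw an independent uniform number $r_{zz'}\in[0,1]$ for each unordered pair with one vertex in $L$ and the other in $R$. Define
\begin{align*}
x_{uv}&=w_{\min(\ell(u),\ell(v))}\quad\text{for each edge $uv$ of $B[X,Y]$},\\
\lambda(z)&=\min\{1,\sighat_{\ell(z)}(N(z))\},\\
H&=\{uv\in B[X,Y]: r_{uv}\le x_{uv}/w_h\},\\
\Gamma(z)&=\{z': P(z',z)\text{ is defined and } r_{zz'}\le w_{\min(\ell(z),\,\ell(P(z',z)))}/w_h\}.
\end{align*}
If $zz'$ is an edge of $H$, then (P2) gives $\ell(P(z',z))\ge\ell(z')$, and so $z'\in\Gamma(z)$. Hence $H$ is a listed subgraph.

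\subsubsection{Correctness}

\begin{claim}\label{cl:loads}
With probability at least $1-n^{-3}$, the following hold for all prefixes $P$ and all $i\le\ell(P)$:
\begin{enumerate}
\item[(i)] $\sigma_i(P)\le1+3\gamma$;
\item[(ii)] $|\sighat_i(P)-\sigma_i(P)|\le2\gamma$;
\item[(iii)] if $\sighat_i(P)\ge1$, then $\sigma_i(P)\ge1-\gamma$.
\end{enumerate}
\end{claim}

\begin{proof}
The prefixes do not depend on the samples. Given $S_0,\dots,S_{i-1}$, the estimate $\sighat_i(P)$ has mean $\sigma_i(P)$. It is a sum of independent variables bounded by $w_h/\rho\le\gamma^2/(C\ln n)$. By Proposition~\ref{prop:chernoff} and a union bound, with probability at least $1-n^{-3}$,
\[
|\sighat_i(P)-\sigma_i(P)|\le\gamma\max\{1,\sigma_i(P)\}\quad\text{for all $P$ and all $i\le h$}.
\]
This gives (iii). For (i), note that $\sigma_0(P)\le1$. If $1\le i\le\ell(P)$, then $\sighat_{i-1}(P)<1$, so $\sigma_{i-1}(P)\le1/(1-\gamma)$. Therefore $\sigma_i(P)\le(1+\gamma)/(1-\gamma)\le1+3\gamma$. Finally, (ii) follows from (i) and the displayed bound.
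\end{proof}

From now on, fix samples for which Claim~\ref{cl:loads} holds. The next claim is the reason the lists are short.

\begin{claim}\label{cl:count}
For each $z'\in L\cup R$, the expected number of lists that contain $z'$ is at most $1.3(h+1)/w_h$.
\end{claim}

\begin{proof}
Let $Z_i$ be the set of $z\in A$ for which $P(z',z)$ is defined and $\min(\ell(z),\ell(P(z',z)))=i$. The expectation equals $\sum_{i=0}^h w_i|Z_i|/w_h$.

Suppose $Z_i$ is nonempty, and let $P$ be the largest of the sets $P(z',z)$ with $z\in Z_i$. By (P1), $Z_i\subseteq P$. Each $z\in Z_i$ has level at least $i$, so it contributes $w_i$ to $\sigma_i(P)$. Since $\ell(P)\ge i$, Claim~\ref{cl:loads}(i) gives $w_i|Z_i|\le\sigma_i(P)\le1.3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:prep}]
We have $x(z)=\sigma_{\ell(z)}(N(z))$. If $\lambda(z)=1$, parts (i) and (iii) of Claim~\ref{cl:loads} give $1-\gamma\le x(z)\le1+3\gamma$. Otherwise part (ii) gives $|x(z)-\lambda(z)|\le2\gamma$. This proves (a).

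If $\lambda(z)<1$, then $\ell(z)=h$. An edge between two such vertices has weight $w_h$ and is always kept. This proves (b).

For (c), let $Z=\{z\in A:\lambda(z)=1\}$. The expected degree of $z$ in $H$ is $x(z)/w_h$. This is at most $1.3/w_h$, and at least $0.9/w_h$ when $z\in Z$. Since $1/w_h\ge C\ln n$, Proposition~\ref{prop:chernoff} shows that, with probability at least $1-n^{-3}$, all degrees are at most $2/w_h$ and all degrees in $Z$ are at least $1/(2w_h)$. Then $H$ has at least $|Z|/(4w_h)$ edges, so $\mu(H)\ge|Z|/8$. By (b),
\[
\mu(B[X,Y])\le\mu(H)+|Z|\le9\mu(H).
\]

For (d), fix $z'$. The events $z'\in\Gamma(z)$ are independent for different $z$. By Claim~\ref{cl:count} and Proposition~\ref{prop:chernoff}, with probability at least $1-n^{-3}$ no vertex lies in more than $2(h+1)/w_h\le3Q(h+1)$ lists. The total length of the lists is then at most $6nQ(h+1)$. So (d) holds for any $D\ge6Q(h+1)/\gamma$.
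\end{proof}

\subsection{Query Algorithm}\label{sec:query}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
Run the preprocessing of Lemma~\ref{lem:prep}, and answer calls with the oracle of Lemma~\ref{lem:lists}. A call makes $O(D^4/\gamma)=O(Q^4\gamma^{-9}\log^4n)$ looks, whether or not the preprocessing succeeded. When it succeeds, (c) and (d) give an expected size of at least $\mu(B[X,Y])/18-3\gamma n/2$. It fails with probability at most $n^{-2}$, so the stated bound follows.
\end{proof}

\section{Boosting Crude Oracles to an Accurate Estimate}\label{sec:boost}

Write $\mu=\mu(B)$. In this section we assume a subroutine $\Match(X,Y)$ that returns a mate oracle for a random matching $M$ of $B[X,Y]$ with
\begin{equation}\label{eq:crude}
\E|M|\ge\mu(B[X,Y])/20-2\gamma n.
\end{equation}
Given $\eps\in(0,1)$, set
\[
k=\lceil2/\eps\rceil,\qquad \beta=4k^2,\qquad T=\lceil800\beta^3/\eps\rceil=O(\eps^{-7}),\qquad K=2^{2T^2}.
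\]

\begin{thm}\label{thm:boost}
There is an algorithm that makes at most $T$ calls to $\Match$ and, with probability at least $0.85$, returns $\tilde\mu$ with
\[
|\tilde\mu-\mu|\le\eps\mu+401\beta\gamma n.
\]
In each call, membership of a vertex in $X\cup Y$ is decided by at most $K$ mate queries to the matchings of earlier calls. After the last call, the algorithm makes $O(K/\gamma^2)$ mate queries. It uses no other access to $B$.
\end{thm}

\subsection{A Template Algorithm}

The algorithm maintains a multiset $F$ of edges of $B$, initially empty. Let $\deg(z)$ be the current degree of $z$ in $F$. Round $t$ has three steps.
\begin{enumerate}
\item Choose $i\in\{0,\dots,\beta-2\}$ uniformly at random. Let $X=\{u\in L:\deg(u)\le i\}$ and $Y=\{v\in R:\deg(v)\le\beta-2-i\}$.
\item Let $M_t$ be the matching returned by $\Match(X,Y)$. Add a copy of each of its edges to $F$.
\item For $j=1,\dots,t$ in turn, delete every remaining edge $uv$ of the copy of $M_j$ that has $\deg(u)+\deg(v)>\beta$.
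\end{enumerate}
Degrees only fall during Step~3. So between rounds,
\begin{equation}\label{eq:inv}
\deg(u)+\deg(v)\le\beta\quad\text{for all }uv\in F.
\end{equation}

We stop after $\tau$ rounds, where $\tau$ is uniform in $\{0,\dots,T-1\}$. The quantity we then estimate is
\[
\Lambda=\sum_{z\in L\cup R}\varphi(\deg(z)),\qquad
\varphi(a)=\min\Big\{1,\max\Big\{0,\frac12+\frac{a-\beta/2}{2k}\Big\}\Big\}.
\]
The function $\varphi$ is nondecreasing and $\frac1{2k}$-Lipschitz. It satisfies $\varphi(0)=0$ and $\varphi(a)+\varphi(\beta-a)=1$.

\subsection{Analysis}

Let $U_t$ be the graph of those edges $uv$ of $B$ that have $\deg(u)+\deg(v)\le\beta-2$ after $t$ rounds.

\begin{claim}\label{cl:under}
With probability at least $0.9$, we have $\mu(U_\tau)\le\eps\mu/2+400\beta\gamma n$.
\end{claim}

\begin{proof}
Imagine running all $T$ rounds. We use the potential of \cite{BS15},
\[
\Phi=(2\beta-1)|F|-\sum_z\deg(z)^2.
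\]
Adding an edge with degree sum at most $\beta-2$ raises $\Phi$ by at least $1$. So does deleting an edge with degree sum at least $\beta+1$. Edges that are added or deleted together are vertex-disjoint, so these gains add up. By \eqref{eq:inv}, we have $|F|\le\beta\mu$ between rounds. Therefore $\sum_{t=1}^T|M_t|\le2\beta^2\mu$.

The graph $U_t$ is the union of the $\beta-1$ graphs $B[X,Y]$ that may be chosen in round $t+1$. By \eqref{eq:crude}, given the first $t$ rounds,
\[
\E|M_{t+1}|\ge\mu(U_t)/(20\beta)-2\gamma n.
\]
Averaging over $t$ gives $\E\,\mu(U_\tau)\le40\beta^3\mu/T+40\beta\gamma n$. The claim follows from Markov's inequality.
\end{proof}

\begin{claim}\label{cl:value}
$(1-\eps/4)\mu-\mu(U_\tau)\le\Lambda\le(1+\eps)\mu$.
\end{claim}

\begin{proof}
A maximum matching of $B$ has at least $\mu-\mu(U_\tau)$ edges outside $U_\tau$. Each has degree sum at least $\beta-1$, so its endpoints contribute at least $1-\frac1{2k}\ge1-\eps/4$ to $\Lambda$. This gives the lower bound.

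For the upper bound, spread each term of $\Lambda$ evenly over the edges of $F$ at that vertex. An edge whose endpoints have degrees $a\ge b$ receives $\varphi(a)/a+\varphi(b)/b$. If $\varphi(b)=0$, this is at most $1/a$. Otherwise $b>\beta/2-k$, and \eqref{eq:inv} gives $a<\beta/2+k$ and $\varphi(a)+\varphi(b)\le1$. The edge then receives at most
\[
\frac1b\le\frac{2k+1}{2k-1}\cdot\frac1a\le\frac{1+\eps}{a}.
\]
Giving each edge of $F$ the reciprocal of its larger endpoint degree defines a fractional matching of $B$. Its value is at most $\mu$, so $\Lambda\le(1+\eps)\mu$.
\end{proof}

\subsection{Implementation with Mate Oracles}

\begin{proof}[Proof of Theorem~\ref{thm:boost}]
We never store $F$. The \emph{state} of a vertex $z$ is the set of indices $j$ for which $z$ has a remaining edge in the copy of $M_j$. The state determines $\deg(z)$.

The template consists of at most $2T^2$ operations, each of which adds or prunes one matching $M_j$. The state of $z$ after an operation is determined by one mate query to $M_j$ and by the earlier states of $z$ and its mate. By induction, the state after $a$ operations can be computed with at most $2^a-1$ mate queries. So $K$ mate queries give any degree, and hence decide membership in $X\cup Y$.

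Finally, sample $\lceil20/\gamma^2\rceil$ vertices uniformly and independently. Let $\tilde\mu$ be $2n$ times the average of $\varphi(\deg(z))$ over the sample. By Chebyshev's inequality, $|\tilde\mu-\Lambda|\le\gamma n$ with probability at least $0.95$. Claims~\ref{cl:under} and~\ref{cl:value} complete the proof.
\end{proof}

\section{$(1+\eps)$-Approximate Distance on Every Poset}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\eps$, and take $T$, $K$ and $\beta$ from Section~\ref{sec:boost}. We may assume that $n$ exceeds any constant depending on $\eps$, since otherwise we can query all of $f$. Set
\[
\eta=\frac1{14\cdot5^T},\qquad \gamma=n^{-\eta},\qquad q_1=1,\qquad q_{t+1}=q_t^5\gamma^{-28}.
\]
Then $q_t=\gamma^{-7(5^{t-1}-1)}$, so $q_t\le\sqrt n$ for all $t\le T+1$.

We run the algorithm of Theorem~\ref{thm:boost}. Its $t$-th call to $\Match$ is implemented by Theorem~\ref{thm:oracle} with $Q_t=\gamma^{-4}q_t$. These parameters satisfy \eqref{eq:params}.

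We claim that a look in the $t$-th call costs at most $q_t$ queries to $f$. For $t=1$, we have $X=L$ and $Y=R$, so one query is enough. Suppose the claim holds up to $t$. Then a mate query to any of $M_1,\dots,M_t$ costs at most
\[
q_t\cdot O(Q_t^4\gamma^{-9}\log^4n)=O(q_t^5\gamma^{-25}\log^4n)
\]
queries. A look in call $t+1$ consists of at most $K$ such mate queries and one query to $f$. For large $n$ its cost is at most $q_{t+1}$, as claimed.

The expected cost of the preprocessing in call $t$ is therefore
\[
q_t\cdot O(n\gamma^{-3}\log^2n/Q_t)=O(n^{1-\eta}\log^2n).
\]
The final sampling costs $O(\gamma^{-2}q_{T+1})=O(n^{1-\eta})$ queries. Abort the run if it exceeds $20$ times the resulting bound on its expected cost. With probability at least $0.8$, the run finishes and its output satisfies $|\tilde\mu-\mu|\le\eps\mu+401\beta n^{1-\eta}$.

Return the median of $\tilde\mu/n$ over $O(\log n)$ independent runs. By Lemma~\ref{lem:dilworth}, the theorem holds with $\delta=\eta/2$.
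\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:width}]
A set is shattered by the monotone Boolean functions exactly when it is an antichain, so this class has VC dimension $w$. Draw samples $y_1,\dots,y_N$ from $\mathcal D$, where $N=O_\eps(w)$ is sufficiently large. By uniform convergence \cite{AB99}, with probability at least $0.9$ the least empirical error of a monotone Boolean function is within $\eps/3$ of the least true error.

Define a constraint system on $[N]$ by $c(i,j)=0$ if $y_i\preceq y_j$, and $c(i,j)=\infty$ otherwise. The least empirical error is the distance of $i\mapsto f(y_i)$ from this system. Indeed, a real solution can be thresholded at $1/2$ and then extended to the poset by upward closure. Apply Theorem~\ref{thm:main} with accuracy $\eps/3$, taking $N$ large enough that $N^{-\delta}\le\eps/3$.
\end{proof}

\section{Factor $2$ with $\Otil(\sqrt n)$ Queries}\label{sec:two}

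We now prove Theorem~\ref{thm:two}. Apply Lemma~\ref{lem:prep} with $X=L$, $Y=R$, $\gamma=\eps/18$ and $Q=\sqrt n$. A look is now a single query, and $D=\Otil(\sqrt n/\gamma^2)$. If \eqref{eq:params} fails or $D>\gamma n$, then $n=\Otil(\sqrt n/\eps^4)$ and we query all of $f$. Otherwise, assume that (a)--(d) hold.

\paragraph{Marking.}
Mark each $z\in L\cup R$ independently with probability $\lambda(z)$. Also mark every vertex whose list is longer than $D$. Let $G$ be the subgraph of $B$ induced by the unmarked vertices. By (b), $G\subseteq H$, so each edge of $G$ appears in the lists of both its endpoints.

\paragraph{Padding.}
Finding the $i$-th neighbor of a vertex in $G$ could take $D$ queries. To avoid this we add dummy vertices, in the spirit of the adjacency matrix reduction in \cite{Beh21}. Give each $z\in L\cup R$ the \emph{slots} $(z,1),\dots,(z,D)$. The slot $(z,j)$ is \emph{genuine} if $\Gamma(z)$ has a $j$-th member and this member is adjacent to $z$ in $G$.

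Split $L\cup R$ into blocks of size $\lceil D/\gamma\rceil$, with one block possibly smaller. Create a \emph{hub} for each pair of a block and an index $j\in[D]$, and a \emph{leaf} for each slot. There are at most $2\gamma n+D\le3\gamma n$ hubs. The graph $G^+$ consists of $G$ and one more edge for each slot $(z,j)$. This edge joins the $j$-th hub of the block of $z$ to the leaf of the slot if the slot is genuine, and to $z$ otherwise.

The graph $G^+$ is simple and has $O(nD)$ vertices and edges. Each $z\in L\cup R$ has one neighbor per slot, and each hub has one neighbor per vertex of its block. Two queries to $f$ decide whether a slot is genuine. So two queries answer any degree or $i$-th neighbor query in $G^+$.

\paragraph{The Estimate.}
Let $M^+$ be the random greedy matching of $G^+$. Let $W$ be the set of vertices of $L\cup R$ that are marked or are matched in $M^+$.

\begin{claim}\label{cl:cover}
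$\mu(B)\le\E|W|\le2\mu(B)+16\gamma n$.
\end{claim}

\begin{proof}
Since $M^+$ is maximal, $W$ is a vertex cover of $B$. This gives the lower bound.

Let $M=M^+\cap G$. A vertex $z$ is matched in $M$ only if it is unmarked, which has probability at most $1-\lambda(z)$. By (a), the weights $x_e+\Pr[e\in M]$ put at most $1+3\gamma$ on each vertex. Hence
\[
|x|+\E|M|\le(1+3\gamma)\mu(B)\le\mu(B)+3\gamma n.
\]
By (a) and (d), the expected number of marked vertices is at most $\sum_z\lambda(z)+\gamma n\le2|x|+7\gamma n$. Every other vertex of $W$ is matched in $M$ or is matched to a hub. So $\E|W|\le2|x|+7\gamma n+2\E|M|+3\gamma n$, and the upper bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
A \emph{trial} draws fresh marks and a uniform vertex $z\in L\cup R$, and uses Proposition~\ref{prop:beh} on $G^+$ to decide whether $z\in W$. The expected costs of all starting vertices add up to $\Otil(nD)$. A trial therefore makes $\Otil(D)$ queries in expectation.

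With probability at least $0.95$, a total of $O(\gamma^{-2})$ trials estimates $\E|W|/n$ within $\gamma$. Add $\gamma$ to this estimate. By Claim~\ref{cl:cover} and Lemma~\ref{lem:dilworth}, the result lies between $\dist(f)$ and $2\,\dist(f)+18\gamma$.

The expected number of queries is $\Otil(\sqrt n/\gamma^3+D/\gamma^2)=\Otil(\sqrt n/\eps^4)$. As in Section~\ref{sec:main}, abort runs that exceed $20$ times this bound, and return the median of $O(\log n)$ runs.
\end{proof}

\section{Grids with Polylogarithmic Queries}\label{sec:grid}

Here $c$ is the monotonicity system of a poset with a biclique cover $(U_j,W_j)$ of weight $s$. Such covers are closely related to the transitive-closure spanners used for monotonicity testing in \cite{BGJRW12}. We replace each biclique by a disperser, which gives a graph similar to the matching covers of \cite{GKK12}. Regard $U_j$ as a subset of $L$ and $W_j$ as a subset of $R$.

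\begin{lem}\label{lem:disperser}
For $0<\gamma\le1/10$, there is a subroutine $\Match$ that satisfies \eqref{eq:crude}, needs no preprocessing looks, and makes $O(s^{12}/\gamma^{13})$ looks per mate query.
\end{lem}

\begin{proof}
Put $\theta=\gamma/(2s)$ and $b_j=|U_j|+|W_j|$. For each $j$, fix at most $\lceil b_j/\theta^2\rceil$ pairs in $U_j\times W_j$ with the following property: whenever $U'\subseteq U_j$ and $W'\subseteq W_j$ both have size at least $\theta b_j$, some fixed pair lies in $U'\times W'$. Such a choice exists, because independent uniform pairs fail with probability at most $2^{b_j}e^{-b_j}<1$. It depends only on the poset and on $\gamma$.

Let $\Gamma(z)$ list the partners of $z$ in the fixed pairs. Let $H$ consist of the fixed pairs that are edges of $B[X,Y]$. This is a listed subgraph. The lists have total length at most $4sn/\theta^2$. So at most $\gamma n$ of them are longer than $D=\lceil4s/(\theta^2\gamma)\rceil=O(s^3/\gamma^3)$.

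Remove from $B[X,Y]$ the endpoints of a maximum matching of $H$. No edge of $H$ remains. Suppose the remaining graph has a matching of size $a\ge2\theta b_j$ inside $U_j\times W_j$. Let $y$ be a median of the values of $f$ at its left endpoints. At least $a/2$ left endpoints have value at least $y$. At least $a/2$ left endpoints have value at most $y$, and their mates have value less than $y$. Every pair of a left endpoint with value at least $y$ and a right endpoint with value less than $y$ is an edge of $B[X,Y]$. One of these pairs is fixed, which is a contradiction. Hence
\[
\mu(B[X,Y])\le2\mu(H)+\sum_j2\theta b_j\le2\mu(H)+\gamma n.
\]
Lemma~\ref{lem:lists} now gives $\E|M|\ge\mu(B[X,Y])/4-2\gamma n$, with $O(D^4/\gamma)$ looks per mate query.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Apply Theorem~\ref{thm:boost} and Lemma~\ref{lem:disperser} with $\gamma'=\gamma/(401\beta)$ in place of $\gamma$. Each round multiplies the cost of a look by $O(Ks^{12}/\gamma'^{13})$. So the total number of queries is $O_\eps(1)\cdot(s/\gamma)^{O(T)}$. The error bound follows from Lemma~\ref{lem:dilworth}.

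It remains to cover the grid. Split $[m]$ recursively into halves. Take the pair (left half, right half) for each split, and the pair $(\{a\},\{a\})$ for each $a\in[m]$. These pairs cover the order on $[m]$. Each element lies in at most $\lceil\log_2m\rceil+1$ first components, and in at most as many second components. The $d$-fold products of these pairs cover the order on $[m]^d$, with weight at most $2(\lceil\log_2m\rceil+1)^d$.
\end{proof}

\appendix
\section{Tables}

\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
Reference & Domain & Guarantee & Queries\\
\hline\hline
\cite{FLNRRS02} & any poset & testing only & $O(\sqrt n)$\\
\hline
Agnostic learning & any poset, Boolean $f$ & additive $\eps$ & $O(w)$\\
\hline
\cite{SS17} & line & factor $1+\eps$ & $\mathrm{polylog}(n)$\\
\hline
\cite{ACCL07,FR10} & $[m]^d$, fixed $d$ & factor growing with $d$ & $\mathrm{polylog}(n)$\\
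\hline\hline
\textbf{Theorem~\ref{thm:main}} & any poset & factor $1+\eps$ & $n^{1-\Omega_\eps(1)}$\\
\hline
\textbf{Theorem~\ref{thm:two}} & any poset & factor $2+\eps$ & $\Otil(\sqrt n)$\\
\hline
\textbf{Theorem~\ref{thm:grid}} & $[m]^d$, fixed $d$ & factor $1+\eps$ & $\mathrm{polylog}(n)$\\
\hline
\textbf{Corollary~\ref{cor:width}} & any poset, Boolean $f$ & additive $\eps$ & $w^{1-\Omega_\eps(1)}$\\
\hline
\end{tabular}
\caption{Query bounds for the distance to monotonicity. Here $\eps$ is a constant, the multiplicative guarantees are stated for $\dist(f)=\Omega(1)$, and $w$ is the width of the poset.}
\label{tab}
\end{table}

\end{document}
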